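\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\AT}{AT}

\title{List edge-colouring with $\Delta+O(\log\Delta)$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vizing conjectured that every simple graph of maximum degree $\Delta$ has list chromatic index at most $\Delta+1$. In the previous general upper bounds, the error term is at least a fixed power of $\Delta$. We prove the bound $\Delta+O(\log\chi)$, where $\chi\le\Delta+1$ is the chromatic number. Thus $\Delta+O(\log\Delta)$ colours suffice for all simple graphs, and $\Delta+O(1)$ suffice when the chromatic number is bounded. The bound also holds for the Alon--Tarsi number of the line graph.

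We further show that lists of size $\Delta+d+O(\log\chi)$ suffice to extend any edge-precolouring of a subgraph of maximum degree $d$. This is optimal up to the logarithmic term, and carries a theorem of Harrelson, McDonald and Puleo from planar graphs over to all graphs.
\end{abstract}

\section{Introduction}

Multigraphs are finite and loopless, and logarithms are to base $2$. For a multigraph $G$ with at least one edge, $\Delta$, $\mu$ and $\chi$ denote its maximum degree, maximum edge multiplicity and vertex chromatic number. The \emph{list chromatic index} $\chi'_\ell(G)$ is the least $k$ such that the edges can be properly coloured from arbitrary lists of size $k$.

The List Edge-Colouring Conjecture asserts that $\chi'_\ell(G)$ equals the chromatic index $\chi'(G)$. A weaker conjecture of Vizing from the 1970s asserts that $\chi'_\ell(G)\le\Delta+1$ for simple graphs.

\subsection*{Previous results}

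Galvin~\cite{Gal} proved that $\chi'_\ell=\Delta$ for bipartite multigraphs. Borodin, Kostochka and Woodall~\cite{BKW} proved the same for simple planar graphs with $\Delta\ge12$, and showed that $\chi'_\ell\le\lfloor3\Delta/2\rfloor$ for all multigraphs. Kostochka~\cite{Kos} proved Vizing's conjecture for girth at least $8\Delta(\ln\Delta+1.1)$. For general simple graphs, the successive asymptotic bounds are as follows.
\begin{center}
\begin{tabular}{ll}
$\Delta+o(\Delta)$ & Kahn~\cite{Kahn}, 1996\\
$\Delta+O(\Delta^{2/3}\sqrt{\log\Delta})$ & H\"aggkvist and Janssen~\cite{HJ}, 1997\\
$\Delta+O(\Delta^{1/2}\log^4\Delta)$ & Molloy and Reed~\cite{MR}, 2000\\
$\Delta+\Delta^{2/5}(\log\Delta)^{O(1)}$ & announced by Molloy~\cite{Mol}
\end{tabular}
\end{center}

A closely related problem is to extend a proper edge-colouring of a subgraph of maximum degree $d$, using $\Delta+t$ colours or lists of that size. When $d<\Delta$, it is necessary that $t\ge d$, even for trees~\cite{HMP}. The condition $t\ge d$ is sufficient for bipartite multigraphs~\cite{EGHKPS,HMP}. For simple planar graphs, Harrelson, McDonald and Puleo~\cite{HMP} proved that $t\ge d+4$ always suffices, and that $t\ge\max(d,1)$ suffices when $\Delta\ge d+16$. For general simple graphs, deleting the forbidden colours from the lists shows that one can take $t$ to be $2d$ plus any of the error terms above.

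\subsection*{New results}

Order the edges of $G$ and let
\[
P_G=\prod_{\substack{e<f\\ e,f\text{ share an end}}}(x_e-x_f).
\]
Let $\AT'(G)$ be the least $k$ such that some monomial with all exponents less than $k$ has a nonzero coefficient in $P_G$. This is the Alon--Tarsi number of the line graph, and $\chi'_\ell(G)\le\AT'(G)$ by~\cite{AT}.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every multigraph $G$ with at least one edge satisfies
\[
\chi'_\ell(G)\le\AT'(G)\le\Delta+C\mu\log\chi .
\]
In particular, every simple graph satisfies $\chi'_\ell(G)\le\Delta+C\log(\Delta+1)$.
\end{theorem}

Thus Vizing's conjecture holds up to an additive constant in every class of bounded chromatic number. A term linear in $\mu$ is necessary, since a triangle with all multiplicities $\mu$ has $\chi'=\Delta+\mu$.

By a theorem of Schauz~\cite{Sch}, the same bound holds for online list edge-colouring. The list total chromatic number is at most $\chi'_\ell+2$ (see~\cite{Noel}), so it too is at most $\Delta+O(\mu\log\chi)$.

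\begin{theorem}\label{pre}
There is an absolute constant $C$ with the following property. Suppose that a subgraph of a multigraph $G$, of maximum degree at most $d$, has been properly edge-coloured. If every other edge has a list of at least
\[
\Delta+d+C\mu\log\chi
\]
colours, then the precolouring extends to a proper edge-colouring of $G$ from these lists.
\end{theorem}

Both theorems rest on the following decomposition theorem.

\begin{theorem}\label{dec}
There is an absolute constant $C_0$ such that the edges of every multigraph with at least one edge can be partitioned into bipartite subgraphs $G_1,\dots,G_m$ with
\[
m\le C_0\log\chi
\qquad\text{and}\qquad
\sum_{i=1}^m\Delta(G_i)\le\Delta+C_0\mu\log\chi .
\]
\end{theorem}

At least $\log\chi$ bipartite subgraphs are always needed. For pseudorandom regular graphs, decompositions into $\log\Delta+O(1)$ regular bipartite spanning subgraphs were found by Ferber, Frederickson, Mao, Yepremyan and Zhu~\cite{FFMYZ}.

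We do not prove Vizing's conjecture itself. Our constants are very large and have not been optimised, so our results do not improve the known bounds for planar graphs or small degrees.

\subsection*{Method}

A theorem of Glynn~\cite{Gly} gives a nonzero Alon--Tarsi coefficient for every $(p-1)$-regular bipartite multigraph, where $p$ is prime. (Jafari~\cite{Jaf} recently applied Glynn's theorem to $K_{p-1}$.) In Section~\ref{s:poly} we show that such coefficients can be multiplied together over an edge-disjoint union, at a cost of one colour per additional part. The device of omitting selected exponents at each vertex is related to the blocked out-degrees of H\"aggkvist and Janssen~\cite{HJ}.

Section~\ref{s:deduce} deduces Theorems~\ref{main} and~\ref{pre} from Theorem~\ref{dec}. Sections~\ref{s:bal} and~\ref{s:dec} prove Theorem~\ref{dec}. The main tool there is a discrepancy bound for all cuts of a weighted graph at once. We derive it from the balancing principle behind the recent proof of the Koml\'os conjecture~\cite{GFL,KL}.

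We include proofs of Glynn's theorem and of the balancing principle, in the forms we need. Apart from these, we use the Combinatorial Nullstellensatz, K\H onig's edge-colouring theorem, and Vinogradov's theorem~\cite{Vin} that every sufficiently large odd integer is a sum of three odd primes.

\section{Multiplying Alon--Tarsi coefficients}\label{s:poly}

We say that a polynomial \emph{contains} a monomial if the coefficient of that monomial is nonzero. Suppose that a multiple of $P_G$ over $\mathbb Q$, possibly involving further variables, contains a monomial in which each $x_e$ has exponent $k_e$. Then $P_G$ contains a divisor of that monomial. Since $P_G$ is homogeneous, the Combinatorial Nullstellensatz~\cite{Alon,AT} shows that $G$ can be edge-coloured from any lists with $|L(e)|>k_e$.

For an ordered set $F$ of edges and a set $J$ of $|F|$ nonnegative integers, put
\[
A(F,J)=\det\bigl(x_e^{\,j}\bigr)_{e\in F,\ j\in J}.
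\]
This is a nonzero polynomial, divisible by $x_e-x_f$ for all distinct $e,f\in F$. We write $E_H(v)$ for the set of edges of $H$ at $v$.

Let $B$ be a $k$-regular multigraph with ordered edges. A proper edge-colouring $\varphi$ with colours $[k]=\{1,\dots,k\}$ restricts to a bijection $E_B(v)\to[k]$ at each vertex $v$. Let $\sgn_v(\varphi)$ be the sign of this bijection, and put
\[
S(B)=\sum_\varphi\prod_v\sgn_v(\varphi).
\]

\begin{lemma}[Glynn~\cite{Gly}]\label{glynn}
If $p$ is prime and $B$ is a $(p-1)$-regular bipartite multigraph, then $S(B)\equiv\pm1\pmod p$.
\end{lemma}

\begin{proof}
Every $n\times n$ matrix $X$ over a field of characteristic $p$ satisfies
\begin{equation}\label{e:glynn}
(\det X)^{p-1}=[z_1^{p-1}\cdots z_n^{p-1}]\ \prod_{i=1}^n\Bigl(\sum_{j=1}^nX_{ij}z_j\Bigr)^{p-1},
\end{equation}
where the brackets denote a coefficient. Indeed, the substitution $z_i\mapsto\sum_jX_{ij}z_j$ preserves the ideal $(z_1^p,\dots,z_n^p)$. It acts on the one-dimensional top-degree part of the quotient ring as multiplication by the right side of~\eqref{e:glynn}. Hence both sides are multiplicative in $X$. They agree on upper and lower triangular matrices, and every square matrix is a product of such matrices.

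Identify each side of $B$ with $[n]$. Take an indeterminate $t_e$ for each edge, and let $X_{ij}$ be the sum of $t_e$ over the edges from left vertex $i$ to right vertex $j$. Comparing coefficients of $\prod_et_e$ in~\eqref{e:glynn} gives
\[
\sum_\varphi\prod_{c=1}^{p-1}\sgn(\pi_{\varphi,c})\equiv((p-1)!)^n\equiv(-1)^n\pmod p,
\]
where $\pi_{\varphi,c}$ is the permutation of $[n]$ given by colour class $c$.

It remains to compare signs. Define bijections $\alpha_\varphi,\beta_\varphi:E(B)\to[n]\times[p-1]$ by sending an edge to its left end and colour, and to its right end and colour, respectively. Define $\alpha,\beta$ in the same way, with the colour replaced by the position of the edge in the order at that end. Then
\[
\prod_v\sgn_v(\varphi)=\sgn(\alpha_\varphi\alpha^{-1})\sgn(\beta_\varphi\beta^{-1}),
\qquad
\prod_c\sgn(\pi_{\varphi,c})=\sgn(\beta_\varphi\alpha_\varphi^{-1}).
\]
These differ by the factor $\sgn(\beta\alpha^{-1})$, which does not depend on $\varphi$.
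\end{proof}

\begin{proposition}\label{glue}
Let $H$ be an edge-disjoint union of spanning bipartite multigraphs $B_1,\dots,B_r$, where $B_i$ is $(p_i-1)$-regular and $p_i$ is an odd prime. Put
\[
D=\sum_{i=1}^r(p_i-1),\qquad K=D+r-1.
\]
There is a $D$-element set $J\subseteq\{0,\dots,K-1\}$ such that $\prod_{v\in V(H)}A(E_H(v),J)$ contains the monomial
\begin{equation}\label{e:mono}
\prod_{i=1}^r\ \prod_{e\in E(B_i)}x_e^{K-i}.
\end{equation}
\end{proposition}

\begin{proof}
Partition $\{0,\dots,D/2-1\}$ into consecutive intervals $I_1<\dots<I_r$ with $|I_i|=(p_i-1)/2$. For $a\in I_i$ define
\[
a^*=K-i-a .
\]
The map $a\mapsto a^*$ is strictly decreasing, with largest value $K-1$ and smallest value $D/2$. Hence the sets $J_i=\{a,a^*:a\in I_i\}$ are disjoint, and $|J_i|=p_i-1$. Let $J$ be their union.

Expand the determinants. A term contributing to~\eqref{e:mono} is a labelling of the half-edges of $H$ such that each vertex sees every label of $J$ exactly once, and the two labels on each edge of $B_i$ sum to $K-i$. Let $n=|V(H)|$. Each label occurs $n$ times, and $B_i$ has $n|I_i|$ edges.

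We claim that, for each $i$ and each $a\in I_i$, the occurrences of $a$ and $a^*$ are paired on $n$ edges of $B_i$. Use induction on $a$. The pairs belonging to smaller values account for all edges of $B_1,\dots,B_{i-1}$, and for all occurrences of labels smaller than $a$. Thus a half-edge labelled $a^*$ lies on an edge of some $B_j$ with $j\ge i$, whose other label $b$ is at least $a$. Then
\[
K-j=a^*+b\ge a^*+a=K-i,
\]
which forces $j=i$ and $b=a$. The $n$ occurrences of $a^*$ therefore use up the $n$ occurrences of $a$. This proves the claim.

It follows that the contributing labellings are obtained by labelling each $B_i$ independently with labels from $J_i$. At each vertex, the sign of the labelling is a fixed sign times the product of the signs of its $r$ restrictions.

A labelling of $B_i$ is determined by the labels at the left ends. The labels at the right ends are their images under the fixed permutation $j\mapsto K-i-j$ of $J_i$. So the labellings of $B_i$ correspond to its proper edge-colourings with colour set $J_i$, and their signed count is $\pm S(B_i)$. The coefficient of~\eqref{e:mono} is therefore $\pm\prod_iS(B_i)$. Each factor is a nonzero integer by Lemma~\ref{glynn}.
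\end{proof}

\section{The colouring theorems}\label{s:deduce}

In this section we assume Theorem~\ref{dec}.

\begin{lemma}\label{embed}
There is an absolute constant $C$ with the following property. Let $\delta,\mu\ge1$ and $\chi\ge2$. Every multigraph $G$ with maximum degree at most $\delta$, multiplicity at most $\mu$ and chromatic number at most $\chi$ is an induced subgraph of a multigraph $H$ as in Proposition~\ref{glue}, with
\[
K+r\le\delta+C\mu\log\chi.
\]
\end{lemma}

\begin{proof}
We may assume that $G$ has an edge, by adding a disjoint one. Take $G_1,\dots,G_m$ from Theorem~\ref{dec}. By Vinogradov's theorem, there is an absolute constant $c$ such that for each $j$ we can find odd primes $p,p',p''$ with
\[
\Delta(G_j)\le(p-1)+(p'-1)+(p''-1)\le\Delta(G_j)+c.
\]
By K\H onig's theorem, $G_j$ splits into three bipartite subgraphs of maximum degrees at most $p-1$, $p'-1$ and $p''-1$. Thus $G$ splits into $r=3m$ spanning bipartite subgraphs $B_i'$, with $\Delta(B_i')\le p_i-1$ and
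\[
\sum_i(p_i-1)\le\delta+C_0\mu\log\chi+cm.
\]

Take two copies of $G$. Form $B_i$ from the two copies of $B_i'$ by joining the two copies of each vertex $v$ with $p_i-1-d_{B_i'}(v)$ new parallel edges. Then $B_i$ is $(p_i-1)$-regular. It is bipartite, as we see by exchanging the sides in the second copy. Let $H$ be the edge-disjoint union of the $B_i$. The bound follows because $K+r<\sum_i(p_i-1)+6m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{embed} with $\delta=\Delta$. The product of determinants in Proposition~\ref{glue} is a multiple of $P_G$, and contains a monomial with all exponents less than $K$. Hence $\AT'(G)\le K$.
\end{proof}

For precolourings we need a version that allows some vertices of larger degree.

\begin{proposition}\label{local}
Let $\delta,\mu\ge1$ and $\chi\ge2$ be integers. Let $G$ have multiplicity at most $\mu$ and chromatic number at most $\chi$, and put $a_v=\max\{d_G(v)-\delta,0\}$. If
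\[
|L(e)|\ge\delta+a_u+a_v+C\mu\log\chi\qquad\text{for every edge }e=uv,
\]
with $C$ as in Lemma~\ref{embed}, then $G$ has a proper edge-colouring from $L$.
\end{proposition}

\begin{proof}
Suppose that an edge $uv$ has $a_u,a_v>0$. Colour it, delete it, and remove its colour from the adjacent lists. Both $a_u$ and $a_v$ fall by one, so the hypothesis is preserved. We may therefore assume that $Z=\{v:a_v>0\}$ is independent.

For each $z\in Z$ choose a set $X_z$ of $a_z$ edges at $z$, and put $X=\bigcup_zX_z$. Form $G'$ by moving the end at $z$ of each edge of $X_z$ to its own new leaf. Then $\Delta(G')\le\delta$. Take $H\supseteq G'$ from Lemma~\ref{embed}, and $J$ from Proposition~\ref{glue}. Since $G'$ is induced in $H$, no edge of $H$ joins a vertex of $Z$ to another vertex of $Z$ or to a new leaf.

Let $\Phi_0$ be the product of $A(E_H(v),J)$ over all vertices $v$ of $H$ other than the new leaves. By Proposition~\ref{glue}, $\Phi_0$ contains a divisor $\prod_ex_e^{k_e}$ of~\eqref{e:mono} that agrees with~\eqref{e:mono} on every edge not incident with a new leaf. In particular,
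\[
k_e\le K-1\ \text{ for all }e,\qquad k_e\ge K-r\ \text{ for }e\in E_H(z),\ z\in Z.
\]

Obtain $\Phi$ from $\Phi_0$ by replacing the factor at each $z\in Z$ with
\[
A\bigl(E_H(z)\cup X_z,\ \{0,\dots,a_z-1\}\cup(J+a_z+r)\bigr).
\]
Any two adjacent edges of $G$ occur in a common determinant, so $P_G$ divides $\Phi$. For $e\notin X$, put $k'_e=k_e+a_z+r$ if $e\in E_H(z)$ for some $z\in Z$, and $k'_e=k_e$ otherwise. Consider the coefficient of $\prod_{e\notin X}x_e^{k'_e}$ in $\Phi$, as a polynomial in the variables $x_f$ with $f\in X$.

In a contributing term, an edge $e\in E_H(z)$ with $z\in Z$ receives exponent at most $K-1$ from its other end. From $z$ it therefore receives at least
\[
(K-r)+(a_z+r)-(K-1)>a_z-1.
\]
So at $z$ the edges of $E_H(z)$ use exactly the exponents $J+a_z+r$, and the edges of $X_z$ use $0,\dots,a_z-1$. The coefficient in question is thus
\[
\pm\,\Psi\cdot\prod_{z\in Z}A(X_z,\{0,\dots,a_z-1\}),
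\]
where $\Psi\ne0$ is the coefficient of $\prod_{e\notin X}x_e^{k_e}$ in $\Phi_0$. This product is nonzero. For $f\in X_z$, its degree in $x_f$ is at most $(K-1)+(a_z-1)$, because $x_f$ occurs in only one factor of $\Phi_0$.

Hence $\Phi$ contains a monomial in which every edge $uv$ of $G$ has exponent less than $K+r+a_u+a_v$. The Combinatorial Nullstellensatz completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pre}]
If $d\ge\Delta$, colour greedily. Otherwise let $\delta=\Delta-d$, let $G_0$ consist of the uncoloured edges, and put $a_v=\max\{d_{G_0}(v)-\delta,0\}$. The number of precoloured edges at $v$ is at most
\[
\min\{d,\ \Delta-d_{G_0}(v)\}=d-a_v.
\]
Remove the colours of adjacent precoloured edges from each list. An edge $uv$ of $G_0$ retains at least $\delta+a_u+a_v+C\mu\log\chi$ colours, so Proposition~\ref{local} applies to $G_0$.
\end{proof}

\section{Balancing vectors against all cuts}\label{s:bal}

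The next lemma is the balancing principle of Guo, Fang and Lu~\cite{GFL}, in the form given by Karingula and Lovett~\cite{KL}. The latter state it for finitely supported distributions. We repeat their proof for densities.

\begin{lemma}[\cite{GFL,KL}]\label{shift}
Let $\rho$ be a probability density on $\R^n$ with finite first moment and mean $m$. Let $v_1,\dots,v_k\in\R^n$ satisfy $\|\rho(\cdot+6v_i)-\rho\|_1\le2/3$. Then there are signs $\xi_i\in\{\pm1\}$ with
\[
m+\sum_i\xi_iv_i\in\conv\{x:\rho(x)>0\}.
\]
\end{lemma}

\begin{proof}
We use induction on $k$, allowing densities on $\R^n\times\{0,1\}^l$ for any $l$. Translations act on the first factor. For $k=0$, the statement is the standard fact that, in finite dimensions, the mean lies in the convex hull of any set of full measure.

For $k\ge1$, put $v=3v_k$ and define a density with one more binary coordinate by
\[
\rho'(x,0)=\tfrac12\max\{\rho(x+v),\rho(x-v)\},\qquad
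\rho'(x,1)=\tfrac12\min\{\rho(x+v),\rho(x-v)\}.
\]
Its mean is $(m,\beta)$, where $\beta=\frac12\bigl(1-\frac12\|\rho(\cdot+2v)-\rho\|_1\bigr)\ge\frac13$. Sorting pairs of numbers does not increase their $\ell_1$-distance, so $\rho'$ satisfies the hypothesis for $v_1,\dots,v_{k-1}$. By induction there are signs and a convex combination
\[
\Bigl(m+\sum_{i<k}\xi_iv_i,\ \beta\Bigr)=\sum_j\lambda_j(x_j,t_j),\qquad\rho'(x_j,t_j)>0.
\]

If $t_j=0$, choose $s_j\in\{\pm1\}$ with $\rho(x_j+s_jv)>0$. Then $\alpha=\sum_{j:t_j=0}\lambda_js_j$ satisfies $|\alpha|\le1-\beta\le2/3$. Choose $\xi_k\in\{\pm1\}$ with $|\xi_k/3-\alpha|\le1/3$.

If $t_j=1$, put $s_j=(\xi_k/3-\alpha)/\beta\in[-1,1]$. In this case $\rho$ is positive at both $x_j+v$ and $x_j-v$. Thus all the points $x_j+s_jv$ lie in $\conv\{\rho>0\}$, and so does
\[
\sum_j\lambda_j(x_j+s_jv)=m+\sum_{i\le k}\xi_iv_i.\qedhere
\]
\end{proof}

We apply this to a Gaussian density weighted by a squared determinant. Bounding translations by Fisher information is also an idea from the recent work on the Koml\'os problem; see~\cite{KL} for its history. Write $y(S)=\sum_{v\in S}y_v$ and $c(S,T)=\sum_{u\in S,\,v\in T}c(u,v)$.

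\begin{lemma}\label{cuts}
Let $b,\lambda,R>0$. Let $U$ be a finite set with symmetric weights $0\le c(u,v)\le b$, such that $c(v,v)=0$ and $\sum_uc(u,v)\ge\lambda$ for every $v$. Let $h_1,\dots,h_k\in\R^U$ satisfy $\|h_i\|_\infty\|h_i\|_1\le R$. Then there are signs $\xi_i$ such that $y=\sum_i\xi_ih_i$ satisfies
\[
|y(S)|\le c(S,U\setminus S)+\Bigl(b+\frac{4000R}{\lambda}\Bigr)|S|\qquad\text{for every }S\subseteq U.
\]
\end{lemma}

\begin{proof}
Let $M$ be the weighted Laplacian plus $bI$. That is, $M_{uv}=-c(u,v)$ for $u\ne v$, and $M_{vv}=b+\sum_uc(u,v)$. The set
\[
\Omega=\{x\in\R^U:M-\diag(x)\text{ is positive definite}\}
\]
is open and convex, and contains $0$.

For $x\in\Omega$ put $\Gamma=\Gamma(x)=(M-\diag(x))^{-1}$. All entries of $\Gamma$ are nonnegative. To see this, write $M-\diag(x)=tI-T$ with $t$ large. Then $T$ has nonnegative entries and eigenvalues in $[0,t)$, so $\Gamma=\sum_{j\ge0}T^j/t^{j+1}$.

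Put $\sigma^2=1000R$. Let $\rho$ be the probability density proportional to
\[
e^{-\|x\|_2^2/(2\sigma^2)}\det(M-\diag(x))^2
\]
on $\Omega$, and zero elsewhere. It is continuously differentiable on $\R^U$. Expectations below are with respect to $\rho$. On $\Omega$ we have
\begin{equation}\label{e:der}
\partial_v\ln\rho=-x_v/\sigma^2-2\Gamma_{vv},\qquad
\partial_u\Gamma_{vw}=\Gamma_{vu}\Gamma_{uw}.
\end{equation}

On $\Omega$, each of $\rho$, $\rho\Gamma_{vw}$ and the first derivatives of $\rho$ is a Gaussian times a polynomial divisible by $\det(M-\diag(x))$. These functions vanish on the boundary of $\Omega$ and decay rapidly at infinity. Their directional derivatives therefore integrate to zero over $\Omega$. All the expectations that follow are integrals of a Gaussian times a polynomial, and so are finite.

\medskip\noindent\emph{The mean.}
Integrating $\partial_v\rho$ and $\partial_v(\rho\Gamma_{vw})$, and using~\eqref{e:der}, gives
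\begin{equation}\label{e:parts}
\Ex x_v=-2\sigma^2\,\Ex\Gamma_{vv},\qquad
\Ex[x_v\Gamma_{vw}]=-\sigma^2\,\Ex[\Gamma_{vv}\Gamma_{vw}].
\end{equation}
Taking expectations in $(M-\diag(x))\Gamma=I$, we obtain
\begin{equation}\label{e:dyson}
(M\,\Ex\Gamma)_{vw}+\sigma^2\,\Ex[\Gamma_{vv}\Gamma_{vw}]=I_{vw}.
\end{equation}
Every column of $M$ sums to $b$, so summing over $v$ gives
\begin{equation}\label{e:sum}
b\sum_v\Ex\Gamma_{vw}+\sigma^2\sum_v\Ex[\Gamma_{vv}\Gamma_{vw}]=1.
\end{equation}
Both terms on the left are nonnegative, so each is at most $1$. Now~\eqref{e:dyson} with $v=w$ yields
\[
\lambda\,\Ex\Gamma_{ww}\le M_{ww}\,\Ex\Gamma_{ww}\le1+\sum_uc(w,u)\,\Ex\Gamma_{uw}\le2.
\]
By~\eqref{e:parts}, the mean $m$ of $\rho$ satisfies
\begin{equation}\label{e:mean}
m_v\ge-4\sigma^2/\lambda=-4000R/\lambda\qquad\text{for all }v.
\end{equation}

\medskip\noindent\emph{Translations.}
Let $h$ be one of the $h_i$. Since $\Gamma$ is positive definite with nonnegative entries, $\Gamma_{vw}^2\le\Gamma_{vw}(\Gamma_{vv}+\Gamma_{ww})/2$. By symmetry and~\eqref{e:sum},
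\[
\Ex\sum_{v,w}h_vh_w\Gamma_{vw}^2
\le\|h\|_\infty\sum_w|h_w|\sum_v\Ex[\Gamma_{vv}\Gamma_{vw}]\le R/\sigma^2.
\]
Since $\int_\Omega\partial_h^2\rho=0$ and $\|h\|_2^2\le R$, it follows that
\[
\Ex\bigl[(\partial_h\ln\rho)^2\bigr]=-\Ex\bigl[\partial_h^2\ln\rho\bigr]
=\frac{\|h\|_2^2}{\sigma^2}+2\,\Ex\sum_{v,w}h_vh_w\Gamma_{vw}^2\le\frac{3}{1000}.
\]
By the Cauchy--Schwarz inequality,
\[
\|\rho(\cdot\pm6h)-\rho\|_1\le6\int|\partial_h\rho|\le6\sqrt{3/1000}<1/3.
\]

\medskip\noindent\emph{Conclusion.}
By the triangle inequality, Lemma~\ref{shift} applies to the product density $\rho\otimes\rho$ and the vectors $(h_i,-h_i)$. Since $\Omega\times\Omega$ is convex, we obtain signs for which both $m+y$ and $m-y$ lie in $\Omega$. Evaluating the two quadratic forms at the indicator vector of $S$ gives
\[
c(S,U\setminus S)+b|S|-m(S)\mp y(S)\ge0.
\]
Together with~\eqref{e:mean}, this proves the lemma.
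\end{proof}

\section{The decomposition}\label{s:dec}

A \emph{weighting} of a multigraph $(V,E)$ is a function $w:E\to\R$. Its \emph{degree} at $v$ is $d_w(v)=\sum_{e\ni v}w_e$, and it is \emph{regular} if all its degrees are equal. Its \emph{support} is the subgraph formed by the edges of nonzero weight. We write $w(u,v)$ for the total weight of the edges joining $u$ and $v$, and $w(v,S)=\sum_{u\in S}w(v,u)$.

We first split a regular multigraph into $O(\log\chi)$ regular weightings whose supports have bounded chromatic number. We then split each of these into boundedly many weightings with bipartite supports. Finally we round. The first two steps use the following standard duality argument.

\begin{lemma}\label{dual}
Let $c$ be a nonnegative weighting of $(V,E)$, let $\kappa\ge0$, and let $t\in\R^V$. Suppose that
\begin{equation}\label{e:dual}
\langle f,t\rangle\le\sum_{e=uv}c_e|f_u+f_v|+\kappa\|f\|_1
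\end{equation}
for all $f\in\{0,\pm1\}^V$. Then there is a weighting $g$ with $|g_e|\le c_e$ for all $e$, and $|d_g(v)-t_v|\le\kappa$ for all $v$.
\end{lemma}

\begin{proof}
For $f\in\R^V$ and $s>0$, let $f^s_v=\sgn(f_v)$ if $|f_v|>s$, and $f^s_v=0$ otherwise. Then
\[
f=\int_0^\infty f^s\,ds,\qquad
|f_v|=\int_0^\infty|f^s_v|\,ds,\qquad
|f_u+f_v|=\int_0^\infty|f^s_u+f^s_v|\,ds.
\]
So~\eqref{e:dual} holds for all real $f$. Its right side is the maximum of $\langle f,\cdot\rangle$ over the compact convex set $\{d_g+z:|g_e|\le c_e,\ \|z\|_\infty\le\kappa\}$. By the separation theorem, $t$ lies in this set.
\end{proof}

\subsection{Reducing to bounded chromatic number}

\begin{lemma}\label{bounded}
Let $G=(V,E)$ be a regular multigraph with chromatic number at most $2^s$, where $s\ge1$ is an integer. Then $\one_E$ is a sum of $s$ nonnegative regular weightings, each with a $2^{14}$-colourable support.
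\end{lemma}

\begin{proof}
Fix a proper vertex colouring by binary strings of length $s$. Put $F_0=E$. Given $F_{j-1}$, choose a $64$-colouring of $V$ that minimises the number of monochromatic edges of $F_{j-1}$. Let $F_j$ consist of those monochromatic edges of $F_{j-1}$ whose ends also agree in the $j$th bit of the fixed colouring. Then $F_s=\emptyset$. The sets $E_j=F_{j-1}\setminus F_j$ partition $E$, and each forms a $128$-colourable subgraph.

For $f\in\{0,\pm1\}^V$ and $F\subseteq E$, put $N_F(f)=\sum_{uv\in F}|f_u+f_v|$. We claim that
\begin{equation}\label{e:contract}
N_{F_j}(f)\le\tfrac1{16}N_{F_{j-1}}(f).
\end{equation}
Let $X=f^{-1}(1)$ and $Y=f^{-1}(-1)$. In the chosen $64$-colouring, independently recolour each vertex of $X$ uniformly from $\{1,\dots,32\}$, and each vertex of $Y$ uniformly from $\{33,\dots,64\}$. No edge between $X$ and $Y$ is now monochromatic. Every other edge $uv$ meeting $X\cup Y$ has $|f_u+f_v|\ge1$, and is monochromatic with probability at most $1/32$. The remaining edges are unaffected.

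By minimality, at most $N_{F_{j-1}}(f)/32$ edges of $F_{j-1}$ meeting $X\cup Y$ were monochromatic before the recolouring. Only these edges contribute to $N_{F_j}(f)$, and each contributes at most $2$. This proves~\eqref{e:contract}.

In particular, $N_{E_1}(f)\ge\frac{15}{16}N_E(f)$. For $j\ge2$, the degree vector $t^j$ of $E_j$ therefore satisfies
\[
\langle f,t^j\rangle\le N_{E_j}(f)\le16^{1-j}N_E(f)\le8^{1-j}N_{E_1}(f).
\]
By Lemma~\ref{dual} with $\kappa=0$, there is a weighting $g^j$ supported on $E_1$, with degree vector $t^j$ and with $|g^j_e|\le8^{1-j}$. The weighting
\[
u=\one_{E_1}+\sum_{j=2}^sg^j
\]
has the same degrees as $\one_E$, so it is regular. It is at least $6/7$ on $E_1$, and zero elsewhere.

Put $\theta_j=2^{-j}$ for $2\le j\le s$, and $\theta_1=1-\sum_{j=2}^s\theta_j>0$. Define
\[
w^1=\theta_1u,\qquad w^j=\theta_ju+\one_{E_j}-g^j\quad(2\le j\le s).
\]
These weightings are regular and sum to $\one_E$. They are nonnegative, because $\frac67\cdot2^{-j}\ge8^{1-j}$ for $j\ge2$. The support of $w^j$ lies in $E_1\cup E_j$, so it is $128^2$-colourable.
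\end{proof}

\subsection{Reducing to bipartite supports}

\begin{lemma}\label{bip}
For each integer $q\ge2$ there are constants $m_q$ and $C_q$ with the following property. Let $w:E\to[0,1]$ be a regular weighting, of degree $D$, of a multigraph with multiplicity at most $\mu$. Suppose that its support is $q$-colourable. Then $w$ is a sum of at most $m_q$ nonnegative weightings with bipartite supports, whose maximum degrees sum to at most $D+C_q\mu$.
\end{lemma}

\begin{proof}
Delete the edges of weight zero. Define constants depending only on $q$ by
\[
N=256q,\qquad\kappa=6+4000\cdot288N,\qquad\kappa_j=(2^j-1)\kappa\quad(0\le j\le N).
\]
The edges can be partitioned into $\lceil\log q\rceil$ bipartite subgraphs, each of weighted degree at most $D$. This proves the lemma when $D/\mu$ is bounded in terms of $q$. We may therefore assume that
\begin{equation}\label{e:large}
D\ge\mu\max\{10^9,\ 10\kappa_N\}.
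\end{equation}

\medskip\noindent\emph{Step 1: a partition into light independent sets.}
We find a partition of $V$ into independent sets $W_1,\dots,W_N$, some possibly empty, such that
\begin{equation}\label{e:light}
w(v,W_j)\le D/100\qquad\text{for all $v$ and $j$.}
\end{equation}
Given $Z\subseteq V$, apply Lemma~\ref{cuts} on $V$ with $c=w/400$ and the vectors $h_z=w(\cdot,z)$ for $z\in Z$. We may take $b=\mu$, $\lambda=D/400$ and $R=\mu D$. For single vertices, the conclusion gives
\[
|y_v|\le D/400+(1+4000\cdot400)\mu\le D/200.
\]
So the signs split $Z$ into two sets $Z'$, each satisfying $w(v,Z')\le w(v,Z)/2+D/400$ for all $v$. Start with the $q$ colour classes and perform eight rounds of splitting. This gives~\eqref{e:light}, since $1/256+1/200<1/100$.

\medskip\noindent\emph{Step 2: states on the double cover.}
The bipartite double cover has two \emph{copies} $(v,+)$ and $(v,-)$ of each vertex $v$. Each edge $uv$ has two \emph{lifts}, $(u,+)(v,-)$ and $(u,-)(v,+)$. Write $\epsilon(a)\in\{\pm1\}$ for the side of a copy $a$, and put $V_j=W_1\cup\dots\cup W_j$.

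A \emph{$j$-state} is a nonnegative weighting $x$ of the double cover, together with a choice of one \emph{dead} copy of each vertex of $V_j$, satisfying the following conditions. All other copies are called \emph{live}.
\begin{enumerate}
\item[(a)] Dead copies have degree $0$. The live copy of a vertex of $V_j$ has degree within $\kappa_j\mu$ of $D$. Both copies of any other vertex have degree within $\kappa_j\mu$ of $D/2$.
\item[(b)] If $e$ has exactly $i$ ends in $V_j$, then each lift of $e$ has weight at most $2^{i-1}(1+1/N)^jw_e$.
\end{enumerate}
In particular, each lift of $e$ has weight at most $6w_e$. Giving both lifts of each edge $e$ the weight $w_e/2$ defines a $0$-state.

\medskip\noindent\emph{Step 3: for $j<N$, every $j$-state is the average of two $(j+1)$-states.}
Let $x$ be a $j$-state, put $W=W_{j+1}$, and let $U$ be the set of live copies of vertices outside $W$. By (a), (b), \eqref{e:large} and~\eqref{e:light}, every $a\in U$ satisfies
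\[
x(a,U)\ge D/2-\kappa_j\mu-6D/100\ge D/4.
\]
For $z\in W$ define $h_z\in\R^U$ by
\[
h_z(a)=\epsilon(a)\bigl(x(a,(z,+))-x(a,(z,-))\bigr).
\]
Then $\|h_z\|_\infty\le6\mu$ and $\|h_z\|_1\le12D$. Apply Lemma~\ref{cuts} on $U$ with $c=x/N$, $b=6\mu$, $\lambda=D/(4N)$ and $R=72\mu D$. We obtain signs $\xi_z$ such that $y=\sum_{z\in W}\xi_zh_z$ satisfies
\[
|y(S)|\le c(S,U\setminus S)+\kappa\mu|S|\qquad\text{for all }S\subseteq U.
\]

Put $t_a=\epsilon(a)y_a$. Given $f\in\{0,\pm1\}^U$, let $S_\pm=\{a:\epsilon(a)f_a=\pm1\}$. An edge $aa'$ within $U$ has its ends on opposite sides, so it lies in exactly $|f_a+f_{a'}|$ of the two cuts defined by $S_+$ and $S_-$. Hence
\[
\langle f,t\rangle=y(S_+)-y(S_-)\le\sum_{e=aa'\text{ within }U}\frac{x_e}{N}\,|f_a+f_{a'}|+\kappa\mu\|f\|_1.
\]
Lemma~\ref{dual} gives a weighting $g$ of the edges within $U$ such that $|g_e|\le x_e/N$ and $|d_g(a)-t_a|\le\kappa\mu$.

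Define a weighting $\gamma$ of the double cover by
\[
\gamma_e=
\begin{cases}
\eta\,\xi_z\,x_e&\text{if $e$ is incident with $(z,\eta)$, where $z\in W$ and $\eta\in\{\pm1\}$},\\
-g_e&\text{if $e$ lies within $U$},\\
0&\text{otherwise.}
\end{cases}
\]
This is well defined because $W$ is independent. For $a\in U$ we have $d_\gamma(a)=t_a-d_g(a)$, so $|d_\gamma(a)|\le\kappa\mu$.

In $x+\gamma$, the weights at $(z,\xi_z)$ are doubled and those at $(z,-\xi_z)$ become zero, for each $z\in W$. In $x-\gamma$ the roles of the two copies are exchanged. In each case, declare the copy whose weights became zero to be dead. Weights within $U$ change by a factor between $1-1/N$ and $1+1/N$, and zero weights remain zero. Since $\kappa_{j+1}=2\kappa_j+\kappa$, both $x+\gamma$ and $x-\gamma$ are $(j+1)$-states.

\medskip\noindent\emph{Step 4: projection.}
By Step 3, the initial state is the average of $2^N$ $N$-states. Project each of them to the original multigraph by adding the weights of the two lifts of each edge. In an $N$-state, every vertex has exactly one live copy. The projection therefore has maximum degree at most $D+\kappa_N\mu$, and the sides of the live copies give a bipartition of its support. Dividing the projections by $2^N$ gives the required decomposition of $w$.
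\end{proof}

\subsection{Rounding}

\begin{proof}[Proof of Theorem~\ref{dec}]
We may assume that $G$ is $\Delta$-regular. Otherwise, repeatedly take two copies of it and join each vertex of degree less than $\Delta$ to its copy by a single edge. This preserves $\Delta$ and $\mu$. It also preserves $\chi$, since the colours can be shifted cyclically in the second copy.

Apply Lemma~\ref{bounded} with $s=\lceil\log\chi\rceil$. The resulting regular weightings take values in $[0,1]$, and their degrees sum to $\Delta$. Apply Lemma~\ref{bip} to each of them, with $q=2^{14}$. We obtain nonnegative weightings $x^1,\dots,x^m$ with bipartite supports such that
\[
\sum_ix^i=\one_E,\qquad m\le m_qs,\qquad\sum_i\max_vd_{x^i}(v)\le\Delta+C_q\mu s.
\]

We round these by the method of Beck and Fiala~\cite{BF}. Call a variable $x^i_e$ \emph{floating} if it lies strictly between $0$ and $1$, and suppose that there are $n>0$ floating variables. Keep all other variables fixed, and require the following quantities to stay constant:
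\begin{itemize}
\item $\sum_ix^i_e$, for each edge $e$ that has a floating variable;
\item $d_{x^i}(v)$, for each pair $(v,i)$ for which this sum involves at least five floating variables.
\end{itemize}
An edge with a floating variable has at least two, and each variable occurs in two degrees. So there are at most $n/2+2n/5<n$ linear constraints. We can therefore move in a direction preserving them until another variable reaches $0$ or $1$. Repeat this until no variable is floating.

A degree $d_{x^i}(v)$ can change only once it involves at most four floating variables, so it increases by at most $4$ in total. Variables equal to zero remain zero. The final weightings are thus the indicators of a partition of $E$ into bipartite subgraphs $G_1,\dots,G_m$, with
\[
\sum_i\Delta(G_i)\le\Delta+C_q\mu s+4m.
\]
Since $q$ is an absolute constant and $s\le2\log\chi$, the theorem follows.
\end{proof}

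This completes the proofs of Theorems~\ref{main} and~\ref{pre}.

\paragraph{The limit of the method.}
Proposition~\ref{glue} costs one colour for each bipartite part after the first, and at least $\log\chi$ parts are needed. For simple graphs, the error term in Theorem~\ref{main} is therefore of the best order that this proposition can give. Whether $\chi'_\ell\le\Delta+O(1)$ holds for all simple graphs remains open.

\end{document}
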